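\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\oN}{\overline{N}}
\newcommand{\Cos}{\mathrm{Cos}}
\newcommand{\Sin}{\mathrm{Sin}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}

\title[Sharp inequalities for intertwining operators]
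{Sharp Hardy--Littlewood--Sobolev Inequalities\\
for the $\Cos^\lambda$ and $\Sin^\lambda$ Transforms\\
on the Flag Manifolds of Semisimple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp Hardy--Littlewood--Sobolev inequalities in arbitrary real rank.
The operators are the standard intertwining operators of the spherical principal
series of a semisimple Lie group $G$, that is, the $\Cos^\lambda$ and
$\Sin^\lambda$ transforms on its full flag manifold. We assume that the root
multiplicities satisfy $m_\alpha+m_{2\alpha}\le 8$, which includes all split,
quasi-split and complex groups and all $\SL(n+1,\K)$. For every $0<t<1$ the
normalized operator with parameter $t\rho$ has norm one from $L^{2/(1+t)}$ to
$L^{2/(1-t)}$, for $t>1$ the inequality is reversed, and the extremal functions
are the $G$-translates of the constants. These results come from a sharp
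interpolation inequality, valid for every strictly dominant parameter and every
element of the Weyl group, which we deduce from unitarity by a contour integral.
\end{abstract}
\maketitle

\section*{Introduction}
\noindent
The intertwining operators of Knapp and Stein appear in convex geometry as
cosine and Radon transforms, and in analysis as Riesz potentials. In both
subjects the basic quantitative question is to find their norms between the
Lebesgue spaces on which the group acts isometrically.

On the sphere $\mathrm{S}^n$, with its invariant probability measure, consider
\[
\cS_tf(x)=\frac{1}{c_t}\int_{\mathrm{S}^n}|x-y|^{-n(1-t)}f(y)\,dy\,,\qquad t>0\,,
\]
where $c_t$ is determined by $\cS_t1=1$. This operator intertwines two principal
series representations of $\mathrm{SO}(n+1,1)$. For $n=1$ it is the
$\Sin^\lambda$ transform on the space of lines in the plane. Lieb's sharp form
\cite{Lieb} of the Hardy--Littlewood--Sobolev inequality states that
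\begin{equation}\label{eq-Lieb}
\|\cS_tf\|_{2/(1-t)}\le\|f\|_{2/(1+t)}\,,\qquad 0<t<1\,,
\end{equation}
with equality only for the conformal images of the constants. The logarithmic
limit $t\to1$ is due to Beckner \cite{Beckner} and to Carlen and Loss \cite{CL}.
For $t>1$ and $f\ge0$ the inequality is reversed, see Dou and Zhu \cite{DZ}.

Frank and Lieb \cite{FL} proved the analogue of (\ref{eq-Lieb}) for
$\mathrm{SU}(n,1)$, and Christ, Liu and Zhang \cite{CLZ} treated
$\mathrm{Sp}(n,1)$ for part of the range of $t$. We refer to \cite{Orsted} for
the representation theoretic point of view. All these groups have real rank one.
For $\SL(n+1,\R)$ acting on projective space the corresponding statements are
Busemann's intersection inequality \cite{Busemann} and the inequalities of
Lutwak and Zhang \cite{LZ}, extended in \cite{APPS}. Related inequalities for
sections of bodies along flags are in \cite{DPP}. For the full flag manifold of
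a simple group of higher rank we know of no published analogue of
(\ref{eq-Lieb}).

\'Olafsson and Pasquale \cite{OP} identified the $\Cos^\lambda$ and
$\Sin^\lambda$ transforms on Grassmann manifolds with standard intertwining
operators, and they asked about other groups and other parabolic subgroups. For
a minimal parabolic subgroup of $\SL(n+1,\K)$ the kernel is a product of powers
of cosines, as for the composite cosine transforms of \cite{OR}. Let now $G$ be
semisimple, let $P$ be a minimal parabolic subgroup, and let $\cS^\lambda$ be
the standard intertwining operator on $\cB=G/P$, normalized by
$\cS^\lambda1=1$. Assume that $m_\alpha+m_{2\alpha}\le8$ for all roots. We show
that
\begin{equation}\label{eq-HLSIntro}
\|\cS^{t\rho}f\|_{2/(1-t)}\le\|f\|_{2/(1+t)}\qquad\text{for all }0<t<1\,,
\end{equation}
we prove the reverse inequality for $t>1$, and we find all extremal functions.
Before normalization, the best constant is thus the value of Harish-Chandra's
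$c$-function at $t\rho$.

The operator $\cS^\lambda$ is a product of rank one operators. Lieb's inequality
cannot simply be iterated along this product, because the factors have different
parameters, and these leave the range of (\ref{eq-Lieb}). We prove instead that
\begin{equation}\label{eq-MainIntro}
\int_\cB(\cS^{\theta\lambda}f)^p(\cS^\lambda g)^{2-p}\le\int_\cB f^pg^{2-p}\,,
\qquad 0<\theta<1\,,\quad p=\frac{2}{1-\theta}\,,
\end{equation}
for positive $f,g$ and all strictly dominant $\lambda$. The exponent in
(\ref{eq-MainIntro}) does not depend on $\lambda$, so this inequality does pass
from the factors to the product. Since $\cS^\rho$ is the projection onto the
constants, it contains (\ref{eq-HLSIntro}) and its reverse.

In rank one we prove (\ref{eq-MainIntro}) with the analytic families of Stein's
interpolation theorem \cite{Stein}. We keep the $L^2$ estimate on the imaginary
axis, and we replace the estimate on the second line by the positivity of the
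kernel, tested against a suitable function as in linear programming bounds
\cite{CE}. Interpolation along a factorization into rank one operators, without
sharp constants, goes back to the work on the Kunze--Stein phenomenon
\cite{Cowling}. Our proof of the inequalities uses no previously known sharp
inequality. For the extremal functions we use the rank one classification in
\cite{Lieb,FL,CLZ}, and the center of mass argument of Hersch \cite{Hersch} as
it is used in \cite{FL}. Two questions are not settled here: the groups with
larger multiplicities, listed in Section \ref{sec1}, and non-minimal parabolic
subgroups.

Sections \ref{sec1} and \ref{sec2} contain the structure theory and the facts on
intertwining operators that we need. The rank one inequality is proved in
Section \ref{sec3}. The main results, Theorems \ref{th-main} and \ref{th-HLS},
follow in Section \ref{sec4}, together with Sobolev, logarithmic and
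Blaschke--Santal\'o inequalities. The extremal functions are determined in
Section \ref{sec5}. In Section \ref{sec6} we write out the case of
$\SL(n+1,\K)$.

\section{Semisimple Lie Groups and Minimal Parabolic Subgroups}\label{sec1}
\noindent
This section fixes the notation. Our references for the structure theory are
\cite{GGA,Knapp}.

Let $G$ be a connected noncompact semisimple Lie group with finite center, with
Cartan decomposition $\fg=\mathfrak{k}\oplus\fs$ and Iwasawa decomposition
$G=KAN$. Write $x=k(x)a(x)n(x)$. Let $M=Z_K(A)$ and $P=MAN$, and let $\oN$ be
the group opposite to $N$. The \emph{flag manifold} is $\cB=G/P=K/M$. Compact
groups and their homogeneous spaces carry their invariant probability measures.
We put $\|f\|_r=(\int|f|^r)^{1/r}$ for every $r\ne0$.

The Killing form gives inner products on $\fs$, $\fa$ and $\fa^*$. Let
$H_\lambda\in\fa$ be dual to $\lambda\in\fa^*$. Denote by $\Delta_0^+$ the set
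of indivisible positive restricted roots, by $m_\alpha$ the multiplicities, by
$\rho$ the half-sum of all positive roots with multiplicities, and by $W$ the
Weyl group, with longest element $w_0$. For $\alpha\in\Delta_0^+$ set
\[
\lambda_\alpha=\frac{\langle\lambda,\alpha\rangle}{\langle\alpha,\alpha\rangle}\,,
\qquad r_\alpha=\frac{m_\alpha}{2}+m_{2\alpha}\,.
\]
If $\alpha$ is simple, then $\rho_\alpha=r_\alpha$. We call $\lambda\in\fa^*$
\emph{strictly dominant} if $\lambda_\alpha>0$ for all $\alpha\in\Delta_0^+$.
Throughout the article we assume that
\begin{equation}\label{eq-M}
m_\alpha+m_{2\alpha}\le8\qquad\text{for all }\alpha\in\Delta_0^+\,.
\end{equation}
By the classification, the only simple Lie algebras excluded by (\ref{eq-M}) are
$\mathfrak{so}(p,q)$ with $|p-q|\ge9$, $\mathfrak{su}(p,q)$ with $|p-q|\ge4$,
$\mathfrak{sp}(p,q)$ with $|p-q|\ge2$, $\mathfrak{e}_{6(-14)}$ and
$\mathfrak{f}_{4(-20)}$.

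A \emph{density} is a nonnegative function with integral one. We write $\cP$ for
the set of Borel functions that are bounded above and below by positive
constants. The group acts on the densities on $\cB$ by
\[
(x\cdot\mu)(b)=a(x^{-1}b)^{-2\rho}\mu(x^{-1}b)\,,
\]
where $a(xb)=a(xk)$ for $b=kM$. The densities $x\cdot1$ are the
\emph{Poisson kernels}.

For a simple root $\alpha$ let $G_\alpha$ be the analytic subgroup generated by
the root spaces of $\pm\alpha$ and $\pm2\alpha$. It has real rank one. Put
$K_\alpha=K\cap G_\alpha$ and $S_\alpha=K_\alpha/(M\cap K_\alpha)$. The map
$h\mapsto\Ad(h)H_\alpha$ identifies $S_\alpha$ with a sphere in
$\fs\cap\fg_{(\alpha)}$, where $\fg_{(\alpha)}$ is the Lie algebra of
$G_\alpha$. The fibers $kS_\alpha$ of $\cB\to K/MK_\alpha$ will be called
\emph{$\alpha$-fibers}. We denote the average over these fibers by $E_\alpha$,
so that
\begin{equation}\label{eq-Fubini}
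E_\alpha f(kM)=\int_{S_\alpha}f(kx)\,dx\,,\qquad
\int_\cB E_\alpha f=\int_\cB f\,.
\end{equation}

If $w=s_{\alpha_l}\cdots s_{\alpha_1}$ is a reduced expression, where the
$\alpha_j$ are simple roots, then the roots
\begin{equation}\label{eq-beta}
\beta_j=s_{\alpha_1}\cdots s_{\alpha_{j-1}}\alpha_j\,,\qquad j=1,\ldots,l\,,
\end{equation}
belong to $\Delta_0^+$.

\begin{lemma}\label{le-h}
Let $w=w_0$ and $h_j=\rho_{\beta_j}/r_{\alpha_j}$. Then $h_j\ge1$ and
\[
\rho=\sum_jh_jr_{\alpha_j}\alpha_j\,,\qquad
|\rho|^2=\sum_jh_jr_{\alpha_j}^2|\alpha_j|^2\,.
\]
\end{lemma}
\begin{proof}
Let $\beta=\beta_j$. In the sum
$2\langle\rho,\beta\rangle=\sum_{\gamma>0}m_\gamma\langle\gamma,\beta\rangle$
the roots with $s_\beta\gamma>0$ contribute zero in total, as $s_\beta$ permutes
them. The other roots have $\langle\gamma,\beta\rangle>0$, and they include the
positive multiples of $\beta$. Thus $\rho_\beta\ge r_\beta=r_{\alpha_j}$.

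The $j$-th reflection subtracts $2\rho_{\beta_j}\alpha_j$ from
$s_{\alpha_{j-1}}\cdots s_{\alpha_1}\rho$. As $w_0\rho=-\rho$, this gives the
first identity. The second is its inner product with $\rho$.
\end{proof}

\section{Principal Series Representations and Intertwining Operators}\label{sec2}
\noindent
We recall the definition of the standard intertwining operators and their
reduction to rank one. Nothing in this section is new.

The spherical principal series acts on functions on $\cB$ by
\[
\pi_\lambda(x)f(b)=a(x^{-1}b)^{-\lambda-\rho}f(x^{-1}b)\,.
\]
For $w\in W$, represented in $K$, and for strictly dominant $\lambda$, define
\[
A(w,\lambda)f(kM)=\frac{1}{\bc_w(\lambda)}\int_{\oN\cap w^{-1}Nw}
a(\bar n)^{-\lambda-\rho}f(kw\,k(\bar n)M)\,d\bar n\,,
\]
where $\bc_w(\lambda)>0$ is chosen so that $A(w,\lambda)1=1$.

For $x\in\oN MAN$ let $\bar a(x)$ be the $A$-component of $x$. For almost all
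$b=kM$ and $b'=k'M$ we can define
\[
|\Cos(b,b')|^\lambda:=\bar a(k^{-1}k')^\lambda\,.
\]
As $\bar a(k(\bar n))=a(\bar n)^{-1}$ and $a(\bar n)^\rho\ge1$, we have
$0<|\Cos|^\rho\le1$ almost everywhere. Near the diagonal this function is
continuous, and on the diagonal it equals $1$. The normalized $\Cos^\lambda$ and
$\Sin^\lambda$ transforms are
\[
\cC^\lambda f(b)=\frac{1}{\bc(\lambda)}\int_\cB|\Cos(b,b')|^{\lambda-\rho}f(b')\,db'\,,
\qquad \cS^\lambda f(kM)=\cC^\lambda f(kw_0M)\,.
\]
Here $\bc(\lambda)=\int_\cB|\Cos(b,b')|^{\lambda-\rho}\,db'$ is Harish-Chandra's
$c$-function. By \cite[\S2]{OP} we have $\cS^\lambda=A(w_0,\lambda)$. The two
transforms differ by a measure preserving bijection of $\cB$, so they satisfy
the same norm inequalities. Note that $\cS^\rho f=\int_\cB f$.

Fix a simple root $\alpha$ and write $S=S_\alpha$ and $r=r_\alpha$. By
(\ref{eq-M}), $S$ is the unit sphere of a real, complex or quaternionic
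hermitian space with inner product $(\cdot,\cdot)$. The Poisson kernels of
$G_\alpha$ are the functions
\begin{equation}\label{eq-Poisson}
x\mapsto\left(\frac{1-|z|^2}{|1-(z,x)|^2}\right)^{r}\,,\qquad|z|<1\,.
\end{equation}
Let $\kappa(x,x')=|1-(x,x')|/2$. The $\Sin^\lambda$ transform of $G_\alpha$ with
$\lambda_\alpha=s$ is
\begin{equation}\label{eq-T}
T(s)f(x)=q(s)\int_S\kappa(x,x')^{s-r}f(x')\,dx'\,,\qquad\Re s>0\,,
\end{equation}
where $1/q$ is the $c$-function of $G_\alpha$. By \cite[Ch.~IV, \S6]{GGA} and the
duplication formula, there is a constant $C>0$ such that
\begin{equation}\label{eq-q}
q(s)=C\,\frac{\Gamma\left(\frac{s+1}{2}+\frac{m_\alpha}{4}\right)}
{\Gamma\left(\frac{s+1}{2}\right)}\,
\frac{\Gamma\left(\frac s2+\frac{m_\alpha}{4}+\frac{m_{2\alpha}}{2}\right)}
{\Gamma\left(\frac s2\right)}\,.
\end{equation}
For $s>0$ the operator $T(s)$ is positivity preserving and fixes $1$, so it maps
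$\cP$ into $\cP$. Moreover $T(r)f=\int_Sf$. About the $K$-spectrum we need only
the following.

\begin{theorem}[Johnson--Wallach \cite{JW}]\label{th-JW}
The space $L^2(S)$ is an orthogonal sum of finite dimensional subspaces,
independent of $s$, one of which consists of the constants. On each of them
$T(s)$ acts by a finite product of factors $(a-s)/(a+s)$ with $a>0$.
\end{theorem}

Hence $T(s)$ extends to a strongly continuous family of contractions of $L^2(S)$
on $\Re s\ge0$, holomorphic in the interior. These operators preserve integrals.
For real $y$ the operator $T(iy)$ is unitary with inverse $T(-iy)$, and
$T(0)=\id$. We denote by $T_\alpha(s)$ the operator on $\cB$ that acts as $T(s)$
on each $\alpha$-fiber.

\begin{theorem}[Schiffmann \cite{Schiffmann}, Knapp--Stein \cite{KS}]\label{th-fact}
Let $\lambda$ be strictly dominant. Then $A(w,\lambda)$ intertwines
$\pi_\lambda$ and $\pi_{w\lambda}$, and in the notation of (\ref{eq-beta})
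\begin{equation}\label{eq-fact}
A(w,\lambda)=T_{\alpha_l}(\lambda_{\beta_l})\cdots T_{\alpha_1}(\lambda_{\beta_1})\,.
\end{equation}
\end{theorem}

We use (\ref{eq-fact}) to define $A(w,iy\lambda)$ for real $y$. These operators
are unitary, strongly continuous in $y$, preserve integrals, and $A(w,0)=\id$.

\section{The Case of Real Rank One}\label{sec3}
\noindent
In this section we work on the sphere $S$. The following lemma is the only place
where (\ref{eq-M}) enters the proof of the inequalities.

\begin{lemma}\label{le-Laplace}
On $\Re s>0$, the function $s^{-4}q(s)$ is the Laplace transform of a positive
measure on $[0,\infty)$.
\end{lemma}
\begin{proof}
The class of such transforms is closed under products. Let $a>0$ and
$\delta,\gamma\ge0$, and let $n\ge\gamma$ be an integer. Then
\begin{equation}\label{eq-Gamma}
s^{-n}\,\frac{\Gamma(as+\delta+\gamma)}{\Gamma(as+\delta)}
=\frac{\Gamma(as+\delta+\gamma)}{\Gamma(as+\delta+n)}\,
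\prod_{j=0}^{n-1}\left(a+\frac{\delta+j}{s}\right)
\end{equation}
belongs to the class. Indeed, the first factor on the right is $1$ if
$n=\gamma$, and otherwise it equals
\[
\frac{1}{\Gamma(n-\gamma)}\int_0^\infty e^{-(as+\delta+\gamma)\xi}
(1-e^{-\xi})^{n-\gamma-1}\,d\xi\,.
\]
If $m_{2\alpha}=0$, then $q(s)$ is a positive multiple of
$\Gamma(s+m_\alpha/2)/\Gamma(s)$, and we take $n=4$. Otherwise
$(m_\alpha,m_{2\alpha})$ is one of $(2,1)$, $(4,1)$, $(6,1)$, $(4,3)$, and we
apply (\ref{eq-Gamma}) to the two quotients in (\ref{eq-q}). We take $n=2$ for
both quotients in the first three cases, and $n=1$ and $n=3$ in the last case.
\end{proof}

Let $0<\theta<1$ and $p=2/(1-\theta)$. For $f,g\in\cP$ and $z\in\C$ define
\[
[f,g]_z=\left(f^pg^{2-p}\right)^{(1-z)/2}g^z\,.
\]
Then $[f,g]_\theta=f$ and $[f,g]_1=g$. Furthermore
$[f,g]_z[f,g]_{-z}=f^pg^{2-p}$, and $[f,g]_{-iy}$ is the complex conjugate of
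$[f,g]_{iy}$ for real $y$. We also introduce the probability measure
\[
dm_\theta(y)=\frac{\theta(1+\theta)}{\pi}\,\frac{dy}{(y^2+\theta^2)(y^2+1)}
\qquad\text{on }\R\,.
\]

\begin{theorem}\label{th-rankone}
Let $\sigma>0$ and $f,g\in\cP$. Put $\tilde f=T(\theta\sigma)f$ and
$\tilde g=T(\sigma)g$. Then
\[
\int_S\tilde f^p\tilde g^{2-p}
+\int_\R\big\|T(i\sigma y)[f,g]_{iy}-[\tilde f,\tilde g]_{iy}\big\|_2^2\,dm_\theta(y)
\le\int_Sf^pg^{2-p}\,.
\]
\end{theorem}
\begin{proof}
Write $[f,g]_z=f_0e^{zu}$ and $[\tilde f,\tilde g]_z=\tilde f_0e^{z\tilde u}$,
where $f_0,\tilde f_0\in\cP$ and $u,\tilde u$ are real and bounded. Let
$E=\int_S\tilde f^p\tilde g^{2-p}$ and
\[
R(z)=\int_S\big(T(\sigma z)[f,g]_z\big)\,[\tilde f,\tilde g]_{-z}\,,\qquad\Re z\ge0\,.
\]
By Theorem \ref{th-JW}, $R$ is continuous, holomorphic for $\Re z>0$, and
bounded on the strip $0\le\Re z\le2$. By construction $R(\theta)=R(1)=E$.
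Consider
\[
I=\frac{1}{2\pi i}\int_{\Re z=2}\frac{R(z)}{(z^2-\theta^2)(z^2-1)}\,dz\,.
\]

We claim that $I\ge0$. By (\ref{eq-T}) we have
$R(z)=q(\sigma z)\int_{S\times S}e^{zX}\,d\Pi$ for $\Re z>0$, where
\begin{align*}
X(x,x')&=\sigma\log\kappa(x,x')+u(x')-\tilde u(x)\,,\\
d\Pi(x,x')&=\kappa(x,x')^{-r}\tilde f_0(x)f_0(x')\,dx\,dx'\,.
\end{align*}
The measure $\Pi$ is positive and $\int e^{2X}d\Pi<\infty$. Put
\[
\varphi(z)=\frac{q(\sigma z)}{(z^2-\theta^2)(z^2-1)}
=\frac{q(\sigma z)}{z^4}\left(1+\frac{\theta^2}{z^2-\theta^2}\right)
\left(1+\frac{1}{z^2-1}\right).
\]
The function $\theta/(z^2-\theta^2)$ is the Laplace transform of
$\sinh(\theta\xi)$, and likewise with $1$ in place of $\theta$. So Lemma
\ref{le-Laplace} shows that, on $\Re z>1$, $\varphi$ is the Laplace transform of
a positive measure. In particular it is bounded on the line $\Re z=2$. For
$\varepsilon>0$ the function $\varphi(z)(1+\varepsilon z)^{-2}$ is again such a
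transform, and it is integrable on that line. By Fourier inversion,
\[
k_\varepsilon(\xi):=\frac{1}{2\pi i}\int_{\Re z=2}
\frac{\varphi(z)e^{z\xi}}{(1+\varepsilon z)^2}\,dz\ge0
\qquad\text{for all }\xi\in\R\,.
\]
Fubini's theorem now gives
\[
\frac{1}{2\pi i}\int_{\Re z=2}
\frac{R(z)\,dz}{(z^2-\theta^2)(z^2-1)(1+\varepsilon z)^2}
=\int k_\varepsilon(X)\,d\Pi\ge0\,.
\]
As $R$ is bounded on the line, the left hand side tends to $I$ when
$\varepsilon\to0$. This proves the claim.

Next move the line of integration in $I$ to the imaginary axis. The residues at
$\theta$ and $1$ add up to
\[
\frac{E}{2\theta(\theta^2-1)}+\frac{E}{2(1-\theta^2)}=-\frac{E}{2\theta(1+\theta)}\,.
\]
Therefore
\begin{equation}\label{eq-key}
\int_\R R(iy)\,dm_\theta(y)-E=2\theta(1+\theta)\,I\ge0\,.
\end{equation}
Finally, since $T(i\sigma y)$ is unitary,
\[
2\,\Re R(iy)=\int_Sf^pg^{2-p}+E
-\big\|T(i\sigma y)[f,g]_{iy}-[\tilde f,\tilde g]_{iy}\big\|_2^2\,.
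\]
Inserting this into the real part of (\ref{eq-key}) proves the theorem.
\end{proof}

\begin{remark}
Expand the inequality $\int\tilde f^p\tilde g^{2-p}\le\int f^pg^{2-p}$ to second
order at $f=g=1$, along a $K$-type on which $T(s)$ has the eigenvalue $\eta(s)$.
The result is
\[
\left|\frac{\eta(\theta\sigma)-\eta(\sigma)}{1-\eta(\theta\sigma)\eta(\sigma)}\right|
\le\frac{1-\theta}{1+\theta}\,.
\]
Thus Theorem \ref{th-rankone} is a nonlinear version of the Schwarz--Pick lemma
for the $K$-spectrum.
\end{remark}

For the case of equality we use the following special case of the classification
of extremal functions in \cite{Lieb} (real case), \cite{FL} (complex case) and
\cite{CLZ} (quaternionic case). In the notation of \cite{CLZ} it is the case
$Q=10$, $\lambda=5$, which lies in the range treated there.

\begin{theorem}[Lieb, Frank--Lieb, Christ--Liu--Zhang]\label{th-class}
If $\mu$ is a density on $S$ with $\|T(r/2)\mu^{3/4}\|_4=1$, then $\mu$ is a
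Poisson kernel.
\end{theorem}

\begin{lemma}\label{le-equal}
In Theorem \ref{th-rankone} put $\mu=f^pg^{2-p}$, and assume that
$\int_S\tilde f^p\tilde g^{2-p}=\int_S\mu$. Then $\mu/\int_S\mu$ is a Poisson
kernel, and
\[
\tilde f^p\tilde g^{2-p}=\mu\,,\qquad
\frac{\tilde g}{g}=\left(\frac{\int_S\mu}{\mu}\right)^{\sigma/r}.
\]
\end{lemma}
\begin{proof}
We may assume that $\int_S\mu=1$. Keep the notation of the last proof, and put
$v=u/\sigma$ and $\tilde v=\tilde u/\sigma$. The remainder term vanishes, so by
continuity $T(iy)(f_0e^{iyv})=\tilde f_0e^{iy\tilde v}$ for all real $y$. At
$y=0$ we get $\tilde f_0=f_0=\mu^{1/2}$. Replacing $y$ by $-y$ and applying
$T(iy)$, we also get $T(iy)(f_0e^{-iy\tilde v})=f_0e^{-iyv}$. A function that is
holomorphic in the right half-plane and continuous on its closure is determined
by its boundary values. Hence
\begin{equation}\label{eq-alls}
T(s)(f_0e^{sv})=f_0e^{s\tilde v}\,,\qquad
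T(s)(f_0e^{-s\tilde v})=f_0e^{-sv}\,,\qquad\Re s\ge0\,.
\end{equation}
Take $s=r$, so that $T(s)$ is the mean value. The second identity gives
$e^{rv}=Cf_0$ for a constant $C>0$, and then the first gives
$e^{r\tilde v}=C/f_0$. Thus $\tilde g/g=e^{\sigma(\tilde v-v)}=\mu^{-\sigma/r}$.
For $s=r/2$ the first identity in (\ref{eq-alls}) now reads
$T(r/2)\mu^{3/4}=\mu^{1/4}$, and Theorem \ref{th-class} applies.
\end{proof}

\section{The Sharp Inequalities}\label{sec4}
\noindent
We return to the group $G$, of arbitrary real rank, and prove the main results.

\begin{theorem}\label{th-main}
Let $w\in W$ have length $l\ge1$, let $\lambda$ be strictly dominant, and let
$0<\theta<1$ and $p=2/(1-\theta)$. For $f,g\in\cP$ put
$\tilde f=A(w,\theta\lambda)f$ and $\tilde g=A(w,\lambda)g$. Then
\[
\int_\cB\tilde f^p\tilde g^{2-p}
+\frac1l\int_\R\big\|A(w,iy\lambda)[f,g]_{iy}-[\tilde f,\tilde g]_{iy}\big\|_2^2\,dm_\theta(y)
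\le\int_\cB f^pg^{2-p}\,.
\]
In particular (\ref{eq-MainIntro}) holds.
\end{theorem}
\begin{proof}
Fix a reduced expression of $w$ and let $\sigma_j=\lambda_{\beta_j}>0$. Define
\begin{equation}\label{eq-chain}
f^{(0)}=f,\quad g^{(0)}=g,\quad
f^{(j)}=T_{\alpha_j}(\theta\sigma_j)f^{(j-1)},\quad
g^{(j)}=T_{\alpha_j}(\sigma_j)g^{(j-1)}\,.
\end{equation}
These functions are in $\cP$. By (\ref{eq-fact}), $f^{(l)}=\tilde f$ and
$g^{(l)}=\tilde g$. Let
\[
\Phi_j(y)=[f^{(j)},g^{(j)}]_{iy}\,,\qquad
D_j(y)=T_{\alpha_j}(i\sigma_jy)\Phi_{j-1}(y)-\Phi_j(y)\,.
\]
Apply Theorem \ref{th-rankone} on each $\alpha_j$-fiber and use
(\ref{eq-Fubini}). This gives
\begin{equation}\label{eq-step}
\|\Phi_j(0)\|_2^2+\int_\R\|D_j(y)\|_2^2\,dm_\theta(y)\le\|\Phi_{j-1}(0)\|_2^2\,.
\end{equation}
The factors of $A(w,iy\lambda)$ are unitary, so
\[
\|A(w,iy\lambda)\Phi_0(y)-\Phi_l(y)\|_2^2
\le\Big(\sum_j\|D_j(y)\|_2\Big)^2\le l\sum_j\|D_j(y)\|_2^2\,.
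\]
The theorem follows by summing (\ref{eq-step}) over $j$.
\end{proof}

\begin{theorem}\label{th-HLS}
The following holds for $\cS^{t\rho}$, and hence also for $\cC^{t\rho}$:
\begin{enumerate}
\item If $0<t<1$ and $f\in L^{2/(1+t)}(\cB)$, then
$\|\cS^{t\rho}f\|_{2/(1-t)}\le\|f\|_{2/(1+t)}$.
\item If $t>1$ and $0\le f\in L^1(\cB)$ is nonzero, then
$\|\cS^{t\rho}f\|_{2/(1-t)}\ge\|f\|_{2/(1+t)}$.
\end{enumerate}
In both cases the constant $1$ is attained at $f=1$.
\end{theorem}
\begin{proof}
As the kernel is positive, we may assume that $f=\mu^{(1+t)/2}$ for a density
$\mu$. Put
\begin{equation}\label{eq-nu}
\nu=\big(\cS^{t\rho}\mu^{(1+t)/2}\big)^{2/(1-t)}\,.
\end{equation}
Both assertions say that $\int_\cB\nu\le1$.

Suppose first that $\mu\in\cP$. We use Theorem \ref{th-main} with $w=w_0$ and
\begin{equation}\label{eq-choice}
(\lambda,\theta,f,g)=
\begin{cases}
\big(\rho,\ t,\ \mu^{(1+t)/2},\ \mu\big)&\text{if }t<1\,,\\
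\big(t\rho,\ 1/t,\ \mu,\ \mu^{(1+t)/2}\big)&\text{if }t>1\,.
\end{cases}
\end{equation}
Recall that $\cS^\rho\mu=1$. In the first case $[f,g]_z=\mu^{(1+z)/2}$ and
$[\tilde f,\tilde g]_z=\nu^{(1-z)/2}$. In the second case the same formulas hold
with $tz$ in place of $z$ on the right. So there is a measure $m$ on $\R$,
depending only on $t$ and $G$ and with a strictly positive density, such that
\begin{equation}\label{eq-remainder}
\int_\cB\nu+\int_\R\big\|A(w_0,iy\rho)\mu^{(1+iy)/2}-\nu^{(1-iy)/2}\big\|_2^2\,dm(y)\le1\,.
\end{equation}

For general $\mu$, let $\mu_n$ be the function $\max\{1/n,\min\{\mu,n\}\}$
divided by its integral, and let $\nu_n$ correspond to $\mu_n$ by (\ref{eq-nu}).
By dominated convergence $\mu_n^{(1+t)/2}\to\mu^{(1+t)/2}$ in $L^1$. The operator
$\cS^{t\rho}$ is a contraction of $L^1$, and
$0<\cS^{t\rho}\mu^{(1+t)/2}<\infty$ almost everywhere. Hence $\nu_n\to\nu$
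almost everywhere along a subsequence. Fatou's lemma gives $\int_\cB\nu\le1$.
\end{proof}

\begin{corollary}\label{co-limits}
The following sharp inequalities hold on $\cB$.
\begin{enumerate}
\item (Sobolev inequality.) Let $0<t<1$, and suppose that $\cS^{t\rho}$ is
positive definite, so that $\pi_{t\rho}$ belongs to the complementary series.
Then every $K$-finite function $u$ satisfies
\[
\|u\|_{2/(1-t)}^2\le\big((\cS^{t\rho})^{-1}u,u\big)_{L^2}\,.
\]
\item (Logarithmic inequality.) For densities $\mu,\mu'\in\cP$,
\[
\int\mu\log\mu+\int\mu'\log\mu'
+\iint\big(\mu(b)\mu'(b')-1\big)\log|\Cos(b,b')|^{2\rho}\,db\,db'\ge0\,.
\]
\item (Blaschke--Santal\'o inequality.) If $\phi,\psi\in\cP$ and
$|\Cos(b,b')|^\rho\le\phi(b)\psi(b')$, then
\[
\int_\cB\phi^{-2}\int_\cB\psi^{-2}\le1\,.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), the Cauchy--Schwarz inequality and Theorem \ref{th-HLS} give, for
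bounded $f$,
\[
|(u,f)|^2\le\big((\cS^{t\rho})^{-1}u,u\big)(\cS^{t\rho}f,f)
\le\big((\cS^{t\rho})^{-1}u,u\big)\|f\|^2_{2/(1+t)}\,.
\]
Now take the supremum over $f$.

For (2), the function $t\mapsto\int\mu^{(1+t)/2}\,\cC^{t\rho}(\mu'^{(1+t)/2})$ is
at most $1$ for $t<1$ and equals $1$ at $t=1$. Its derivative at $t=1$ is
therefore nonnegative. This derivative is half the left hand side in (2).

For (3) we may assume that $\int\psi^{-2}=1$. Let $t>1$ and $f=\psi^{-1-t}$. Then
$\cC^{t\rho}f\le\bc(t\rho)^{-1}\phi^{t-1}$, and Theorem \ref{th-HLS} gives
$\bc(t\rho)^{2/(t-1)}\int\phi^{-2}\le1$. The number $\bc(t\rho)^{1/(t-1)}$ is the
$L^{t-1}$ norm of $|\Cos|^\rho$, so it tends to $1$ as $t\to\infty$.

In all three cases there is equality for the constant function $1$.
\end{proof}

The next consequence bounds the entropy of a density by its entropies along the
fibers. It will be used in Section \ref{sec5}. From now on we fix a reduced
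expression of $w_0$ and use the numbers $h_j$ of Lemma \ref{le-h}.

\begin{theorem}\label{th-entropy}
For every density $\mu\in\cP$ on $\cB$,
\[
\int_\cB\mu\log\mu\le\sum_jh_j\int_\cB\mu\log\frac{\mu}{E_{\alpha_j}\mu}\,.
\]
\end{theorem}
\begin{proof}
We first work on a sphere $S=S_\alpha$. Let $\chi,g\in\cP$, where $\chi$ is a
density, and put $D=\int\chi\log\chi$. We claim that
\begin{equation}\label{eq-Gibbs}
\int_S\chi\log\frac{T(hr)g}{g}\ge-hD\qquad\text{for }h\ge1\,.
\end{equation}
Jensen's inequality gives $\log\int e^\phi\ge\int\chi\phi-D$ for bounded $\phi$.
With $\phi=\log g$ this is the claim for $h=1$. For $h>1$ it gives the first and
the last inequality in
\begin{align*}
\int\chi\log T(hr)g+\frac{h-1}{2}D&\ge\log\|T(hr)g\|_{2/(1-h)}\\
&\ge\log\|g\|_{2/(1+h)}\ge\int\chi\log g-\frac{h+1}{2}D\,,
\end{align*}
and the middle one is Theorem \ref{th-HLS} (2) for $G_\alpha$. This proves
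(\ref{eq-Gibbs}).

Now let $g^{(0)}=\mu$ and $g^{(j)}=T_{\alpha_j}(h_jr_{\alpha_j})g^{(j-1)}$. By
(\ref{eq-fact}) the last of these functions is $\cS^\rho\mu=1$. Apply
(\ref{eq-Gibbs}) on each $\alpha_j$-fiber with $\chi=\mu/E_{\alpha_j}\mu$,
multiply by $E_{\alpha_j}\mu$ and integrate. We obtain
\[
\int_\cB\mu\log\frac{g^{(j)}}{g^{(j-1)}}\ge-h_j\int_\cB\mu\log\frac{\mu}{E_{\alpha_j}\mu}\,.
\]
The sum of these inequalities is the assertion.
\end{proof}

\section{The Extremal Functions}\label{sec5}
\noindent
In this section we determine when equality holds in Theorem \ref{th-HLS}. Fix
$t>0$ with $t\ne1$. We call a density $\mu$ \emph{extremal} if
$\mu^{(1+t)/2}\in L^1(\cB)$ and the function $\nu$ in (\ref{eq-nu}) has integral
one. Since $\cS^{t\rho}$ intertwines $\pi_{t\rho}$ and $\pi_{-t\rho}$, replacing
$\mu$ by $x\cdot\mu$ replaces $\nu$ by $x\cdot\nu$. Thus $G$ preserves the set of
extremal densities, and this set contains the Poisson kernels.

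\begin{lemma}\label{le-bounded}
If $\mu$ is extremal, then $\nu=\mu$, and $\mu\in\cP$ after a change on a null
set.
\end{lemma}
\begin{proof}
Let $\mu_n$ and $\nu_n$ be as in the proof of Theorem \ref{th-HLS}, with
$\nu_n\to\nu$ almost everywhere. As $\int\nu_n\le1=\int\nu$, we have
$\nu_n\to\nu$ in $L^1$. Hence, for each $y$, $\nu_n^{(1-iy)/2}\to\nu^{(1-iy)/2}$
and $\mu_n^{(1+iy)/2}\to\mu^{(1+iy)/2}$ in $L^2$. By (\ref{eq-remainder}),
Fatou's lemma and continuity in $y$,
\begin{equation}\label{eq-unitary}
A(w_0,iy\rho)\mu^{(1+iy)/2}=\nu^{(1-iy)/2}\qquad\text{for all }y\in\R\,.
\end{equation}
For $y=0$ this says that $\mu=\nu$.

The kernel $|\Cos|^{(t-1)\rho}$ is at least $1$ if $t<1$ and at most $1$ if
$t>1$. In both cases (\ref{eq-nu}) shows that $\mu=\nu\ge\delta$ for some
$\delta>0$. Integrating (\ref{eq-unitary}) over $\cB$, we get
$\int\mu^{(1+iy)/2}=\int\mu^{(1-iy)/2}$ for all $y$. So the image of the finite
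measure $\mu^{1/2}db$ under $\log\mu$ is symmetric about the origin. Therefore
$\mu\le1/\delta$ almost everywhere.
\end{proof}

\begin{lemma}\label{le-fibers}
If $\mu$ is extremal, then $\mu/E_{\alpha_j}\mu$ is a Poisson kernel on almost
every $\alpha_j$-fiber, for each $j$, and
\begin{equation}\label{eq-log}
\log\mu=\sum_jh_j\log\frac{\mu}{E_{\alpha_j}\mu}\,.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{le-bounded} we can form the functions (\ref{eq-chain}) for the data
(\ref{eq-choice}). The numbers $\|\Phi_j(0)\|_2^2$ in (\ref{eq-step}) are
nonincreasing, and the first and the last are equal to $1$. So Lemma
\ref{le-equal} applies at each step on almost every fiber. By induction
$(f^{(j)})^p(g^{(j)})^{2-p}=\mu$ for all $j$. This gives the first assertion, and
also
\[
\log\frac{g^{(j-1)}}{g^{(j)}}
=\frac{\lambda_{\beta_j}}{r_{\alpha_j}}\log\frac{\mu}{E_{\alpha_j}\mu}\,.
\]
Sum over $j$. If $t<1$, then $\lambda=\rho$ and $g/\tilde g=\mu$. If $t>1$, then
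$\lambda=t\rho$ and $g/\tilde g=\mu^{(1+t)/2}\nu^{(t-1)/2}=\mu^t$. In both cases
we obtain (\ref{eq-log}).
\end{proof}

Define $\omega:\cB\to\fs$ by $\omega(kM)=\Ad(k)H_\rho$.

\begin{lemma}\label{le-center}
Every density $\mu\in\cP$ has a $G$-translate $\mu'$ with $\int_\cB\omega\mu'=0$.
\end{lemma}
\begin{proof}
Let $L_\mu(x)=\int\mu\log\big((x\cdot1)/\mu\big)$. By Jensen's inequality,
\[
L_\mu(x)\le2\log\int\big(\mu\,(x\cdot1)\big)^{1/2}
\le\log\|\mu\|_\infty+2\log\Xi(x)\,,
\]
where $\Xi(x)=\int a(x^{-1}b)^{-\rho}db$ is Harish-Chandra's spherical function.
As $\Xi$ vanishes at infinity, $L_\mu$ has a maximum at some $x_0$. Put
$\mu'=x_0^{-1}\cdot\mu$. A change of variables gives $L_{\mu'}(x)=L_\mu(x_0x)$,
so $L_{\mu'}$ is maximal at the identity. For $Y\in\fs$, the derivative of
$\rho(\log a(\exp(\varepsilon Y)k))$ at $\varepsilon=0$ is
$\langle Y,\Ad(k)H_\rho\rangle$. Hence $\int\langle Y,\omega\rangle\mu'=0$ for
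all $Y$.
\end{proof}

\begin{theorem}\label{th-extremal}
A nonzero function $f$ gives equality in Theorem \ref{th-HLS} if and only if $f$
is a constant multiple of $\pi_{t\rho}(x)1$ for some $x\in G$.
\end{theorem}
\begin{proof}
The kernel is positive almost everywhere, so equality in (1) forces $f$ to have
constant argument. As $\pi_{t\rho}(x)1=(x\cdot1)^{(1+t)/2}$, it remains to show
that every extremal density $\mu$ is a Poisson kernel. By Lemmas
\ref{le-bounded} and \ref{le-center} we may assume that $\mu\in\cP$ and
$\int\omega\mu=0$. We will prove that then $\mu=1$.

Integrating (\ref{eq-log}) against $\mu$, we see that $\mu$ gives equality in
Theorem \ref{th-entropy}. For a bounded function $\phi$ on $\cB$ write
$\mathsf{M}_j\phi=E_{\alpha_j}(\phi\mu)/E_{\alpha_j}\mu$ for its mean over the
$\alpha_j$-fibers with respect to $\mu$. If $\phi$ is real and $\int\phi\mu=0$,
apply Theorem \ref{th-entropy} to $(1+\varepsilon\phi)\mu$ and take the second
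derivative at $\varepsilon=0$. This gives
\[
\int\phi^2\mu\le\sum_jh_j\int(\phi-\mathsf{M}_j\phi)^2\mu\,.
\]
Take $\phi=\langle Y,\omega\rangle$ and sum over an orthonormal basis of $\fs$.
Since $|\omega|=|\rho|$, we get
\begin{equation}\label{eq-second}
|\rho|^2\le\sum_jh_j\int|\omega-\mathsf{M}_j\omega|^2\mu\,.
\end{equation}

Write $H_\rho=r_{\alpha_j}H_{\alpha_j}+H'$. Then $\alpha_j(H')=0$, so
$K_{\alpha_j}$ fixes $H'$. Let $\omega_j(kM)=\Ad(k)H_{\alpha_j}$. It follows that
$\omega-r_{\alpha_j}\omega_j$ is constant on the $\alpha_j$-fibers, and hence
\[
\int|\omega-\mathsf{M}_j\omega|^2\mu
=r_{\alpha_j}^2\Big(|\alpha_j|^2-\int|\mathsf{M}_j\omega_j|^2\mu\Big)\,.
\]
By Lemma \ref{le-h}, (\ref{eq-second}) becomes
$\sum_jh_jr_{\alpha_j}^2\int|\mathsf{M}_j\omega_j|^2\mu\le0$. Thus
$\mathsf{M}_j\omega_j=0$ for every $j$.

So on almost every $\alpha_j$-fiber the Poisson kernel $\mu/E_{\alpha_j}\mu$ has
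its center of mass at the center of the sphere. The function (\ref{eq-Poisson})
is strictly larger at $x$ than at $-x$ whenever $\Re(z,x)>0$. Its center of mass
therefore vanishes only if $z=0$. We conclude that $\mu=E_{\alpha_j}\mu$ for all
$j$, and (\ref{eq-log}) gives $\mu=1$.
\end{proof}

\section{The Case of the Flag Manifolds of $\SL(n+1,\K)$}\label{sec6}
\noindent
Let $\K$ be $\R$, $\C$ or $\HH$, let $d=\dim_\R\K$, and let $G=\SL(n+1,\K)$. All
roots have multiplicity $d$, so (\ref{eq-M}) holds. The points of $\cB$ are the
flags $b=(b_1\subset\cdots\subset b_n)$ in $\K^{n+1}$ with $\dim_\K b_j=j$.

For two $j$-dimensional subspaces, let $|\Cos(b_j,b_j')|^d$ be the factor by
which the orthogonal projection from $b_j$ to $b_j'$ multiplies real volume, as
in \cite[\S4]{OP}. Write $\lambda=(\lambda_1,\ldots,\lambda_{n+1})$ in the
coordinates given by the diagonal entries of $\fa$.

\begin{lemma}\label{le-SL}
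We have
\[
|\Cos(b,b')|^{\lambda-\rho}=\prod_{j=1}^n|\Cos(b_j,b'_j)|^{\lambda_j-\lambda_{j+1}-d}
\]
and
\[
\bc(t\rho)=\prod_{h=1}^n\left(
\frac{\Gamma\left(\frac{tdh}{2}\right)\Gamma\left(\frac{d(h+1)}{2}\right)}
{\Gamma\left(\frac{d(th+1)}{2}\right)\Gamma\left(\frac{dh}{2}\right)}\right)^{n+1-h}.
\]
\end{lemma}
\begin{proof}
Let $b=kM$, $b'=k'M$, and $\bar a(k^{-1}k')=\mathrm{diag}(a_1,\ldots,a_{n+1})$.
The upper left $j\times j$ block of $k^{-1}k'$ is the matrix of the orthogonal
projection from $b_j'$ to $b_j$ in orthonormal bases. Its real determinant has
absolute value $(a_1\cdots a_j)^d$. Hence $|\Cos(b_j,b_j')|=a_1\cdots a_j$. As
$\rho_j-\rho_{j+1}=d$, the first formula follows.

There are $n+1-h$ positive roots $\beta$ of height $h$, and they satisfy
$\rho_\beta=dh/2$. The rank one $c$-function is a multiple of
$\Gamma(s)/\Gamma(s+d/2)$. The second formula is therefore the
Gindikin--Karpelevich formula \cite[Ch.~IV, \S6]{GGA}, normalized by
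$\bc(\rho)=1$.
\end{proof}

\begin{theorem}\label{th-SL}
Let $0<t<1$. For $f,g\in L^{2/(1+t)}(\cB)$,
\[
\left|\iint\frac{f(b)\,g(b')}{\prod_{j=1}^n|\Cos(b_j,b_j')|^{d(1-t)}}\,db\,db'\right|
\le\bc(t\rho)\,\|f\|_{2/(1+t)}\|g\|_{2/(1+t)}\,,
\]
and the constant $\bc(t\rho)$ of Lemma \ref{le-SL} is best possible. For $t>1$
and nonnegative integrable $f,g$ the inequality is reversed.
\end{theorem}
\begin{proof}
Combine Theorem \ref{th-HLS} and Lemma \ref{le-SL} with H\"older's inequality if
$t<1$, and with its reverse form if $t>1$. There is equality for $f=g=1$.
\end{proof}

\begin{remark}
The range $t>0$ is exactly the range in which the kernel in Theorem \ref{th-SL}
is integrable. For $\SL(n+1,\K)$, Theorem \ref{th-entropy} reads
\[
\int\mu\log\mu\le\sum_{j=1}^nj(n+1-j)\int\mu\log\frac{\mu}{E_j\mu}\,,
\]
where $E_j$ averages over $b_j$ with the other subspaces fixed. For $n=2$ and
$\K=\R$ this is the entropy form of Busemann's intersection inequality in $\R^3$.
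His proof \cite{Busemann} also derives an upper bound from a reverse inequality
on subspaces of lower dimension, as we did in Theorem \ref{th-entropy}.
\end{remark}

\begin{remark}
Lemma \ref{le-Laplace} is false if $m_\alpha+m_{2\alpha}>8$, because $q(s)$ grows
like $s^{(m_\alpha+m_{2\alpha})/2}$. We do not know whether Theorem
\ref{th-rankone} remains true in that case. If it does, then the proofs of
Theorems \ref{th-main} and \ref{th-HLS} apply without change to every semisimple
Lie group.
\end{remark}

\begin{thebibliography}{99}

\bibitem{APPS} R. Adamczak, G. Paouris, P. Pivovarov and P. Simanjuntak,
\emph{From intersection bodies to dual centroid bodies: a stochastic approach to
isoperimetry}, J. Eur. Math. Soc. (2025).

\bibitem{Beckner} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and
the Moser--Trudinger inequality}, Ann. of Math. \textbf{138} (1993), 213--242.

\bibitem{Busemann} H. Busemann, \emph{Volume in terms of concurrent
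cross-sections}, Pacific J. Math. \textbf{3} (1953), 1--12.

\bibitem{CL} E. Carlen and M. Loss, \emph{Competing symmetries, the logarithmic
HLS inequality and Onofri's inequality on $S^n$}, Geom. Funct. Anal. \textbf{2}
(1992), 90--104.

\bibitem{CLZ} M. Christ, H. Liu and A. Zhang, \emph{Sharp
Hardy--Littlewood--Sobolev inequalities on quaternionic Heisenberg groups},
Nonlinear Anal. \textbf{130} (2016), 361--395; arXiv:1407.3417.

\bibitem{CE} H. Cohn and N. Elkies, \emph{New upper bounds on sphere packings I},
Ann. of Math. \textbf{157} (2003), 689--714.

\bibitem{Cowling} M. Cowling, \emph{The Kunze--Stein phenomenon}, Ann. of Math.
\textbf{107} (1978), 209--234.

\bibitem{DPP} S. Dann, G. Paouris and P. Pivovarov, \emph{Affine isoperimetric
inequalities on flag manifolds}, arXiv:1902.09076.

\bibitem{DZ} J. Dou and M. Zhu, \emph{Reversed Hardy--Littlewood--Sobolev
inequality}, Int. Math. Res. Not. (2015), 9696--9726.

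\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{Sharp constants in several
inequalities on the Heisenberg group}, Ann. of Math. \textbf{176} (2012),
349--381.

\bibitem{GGA} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press,
1984.

\bibitem{Hersch} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de
membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris \textbf{270} (1970),
A1645--A1648.

\bibitem{JW} K. D. Johnson and N. R. Wallach, \emph{Composition series and
intertwining operators for the spherical principal series I}, Trans. Amer. Math.
Soc. \textbf{229} (1977), 137--173.

\bibitem{Knapp} A. W. Knapp, \emph{Representation Theory of Semisimple Groups},
Princeton University Press, 1986.

\bibitem{KS} A. W. Knapp and E. M. Stein, \emph{Intertwining operators for
semisimple groups II}, Invent. Math. \textbf{60} (1980), 9--84.

\bibitem{Lieb} E. H. Lieb, \emph{Sharp constants in the
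Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. \textbf{118}
(1983), 349--374.

\bibitem{LZ} E. Lutwak and G. Zhang, \emph{Blaschke--Santal\'o inequalities},
J. Differential Geom. \textbf{47} (1997), 1--16.

\bibitem{OP} G. \'Olafsson and A. Pasquale, \emph{The $\Cos^\lambda$ and
$\Sin^\lambda$ transforms as intertwining operators between generalized principal
series representations of $\SL(n+1,\K)$}, Adv. Math. \textbf{229} (2012),
267--293.

\bibitem{Orsted} B. {\O}rsted, \emph{Analysis on flag manifolds and Sobolev
inequalities}, arXiv:1207.6302.

\bibitem{OR} E. Ournycheva and B. Rubin, \emph{Composite cosine transforms},
Mathematika \textbf{52} (2005), 53--68.

\bibitem{Schiffmann} G. Schiffmann, \emph{Int\'egrales d'entrelacement et
fonctions de Whittaker}, Bull. Soc. Math. France \textbf{99} (1971), 3--72.

\bibitem{Stein} E. M. Stein, \emph{Interpolation of linear operators}, Trans.
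Amer. Math. Soc. \textbf{83} (1956), 482--492.

\end{thebibliography}

\end{document}
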